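\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathcal{M}}
\newcommand{\tm}{\widetilde{\mathcal{M}}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Trans}}

\title{The Cohomology of $G_2(\Z)$}
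\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cohomology of $G_2(\Z)$ in every degree, with coefficients in every irreducible finite dimensional representation of $G_2$. This extends the theorem of Bajpai and Guan on its Eisenstein part. The inner cohomology is concentrated in degree $4$ and we give a closed formula for its dimension. In each degree the restriction to the boundary is either zero or surjective. In particular, $G_2(\Z)$ has the rational cohomology of the $4$-sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be an arithmetic subgroup of a semisimple $\Q$-group, $\rS_\Gamma$ its locally symmetric space and $\partial\rS_\Gamma$ the boundary of the Borel--Serre compactification. A rational representation $\m$ gives a sheaf $\tm$, and $H^q(\Gamma,\m)=H^q(\rS_\Gamma,\tm)$. The kernel and the image of the restriction map
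\[
r^q:H^q(\rS_\Gamma,\tm)\longrightarrow H^q(\partial\rS_\Gamma,\tm)
\]
are the \emph{inner cohomology} $H^q_!$ and the \emph{Eisenstein cohomology} $H^q_{Eis}$. Since the work of Harder \cite{Harder}, the image has been studied by means of Eisenstein series and $L$-values on Levi subgroups. The kernel contains the cusp forms of the group itself and calls for other methods.

The purpose of this article is to compute both for $\Gamma=G_2(\Z)$ and every irreducible representation $\m_\lambda$. We write the highest weight as $\lambda=m_1\gamma_1+m_2\gamma_2$, where $\m_{\gamma_1}$ has dimension $7$.

Eisenstein classes for $G_2$ were constructed by Li and Schwermer \cite{LS}. Bajpai and Guan \cite{BG} determined the boundary and Eisenstein cohomology of $G_2(\Z)$ for all $\lambda$. Their main theorem leaves $H^\bullet_!$ undetermined, and for $m_1m_2=0$ it is phrased in terms of the vanishing of central $L$-values. On the cuspidal side, Dalal \cite{Dalal} counted the quaternionic forms of level one. These account for one of the three discrete series, on the wall $m_1=0$, $m_2>0$. Non-tempered packets were constructed by Gan and Gurevich \cite{GG}, and Mundy \cite{Mundy} located another family of them in cuspidal cohomology, assuming Arthur's conjectures. Recently Gan \cite{Gan} and Gan, Shin and Takanashi \cite{GST} began to study $G_2$ through the trace formula of $\PGSO_8$ twisted by triality, and obtained a weak transfer to $\GL_8$. Takanashi \cite{Tak} proved the multiplicity formula for parameters coming from cusp forms on $\PGL_3$ and from generic parameters of $\SO_4$. To our knowledge the Betti numbers of $G_2(\Z)$ have not been determined before.

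We compare three stable trace formulas. The comparison of $G_2$ with its compact form follows Dalal, who credits the idea to Chenevier and Ta\"ibi. For $m_1m_2=0$ it is not sufficient, because it does not detect a class in degrees $3$ and $5$ accompanied by two classes in degree $4$. To control such classes we use Gan's twisted formula. The group $\SO_4$ makes the same non-tempered contribution to the formula for $G_2$ and to the twisted formula, so it cancels. The non-tempered multiplicities for $G_2$ are then bounded by multiplicities for $\SO_8$, which Arthur's classification reduces to root numbers. A theorem of Jin \cite{Jin} shows that residues of Eisenstein series attain the bound.

The stabilization of the trace formula \cite{Ar03,MW} and the classification \cite{Ar13} are used throughout. They are unconditional by the preprints \cite{AGIKMS,HD}. The preprint \cite{Jin} is needed only when $m_1$ is odd and $m_2=0$. We call these weights \emph{exceptional}.

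\subsection{Main results}
\begin{itemize}
\item Theorem~\ref{spectrum} gives, Hecke equivariantly, the multiplicity of every cohomological representation in the discrete spectrum of $G_2(\Z)\backslash G_2(\R)$. Every cohomological cusp form of level one belongs to the discrete series at infinity.
\item Theorem~\ref{main} gives $H^q(G_2(\Z),\m_\lambda)$, with its inner and Eisenstein parts, for all $q$ and all $\lambda$. The answer involves only dimensions of spaces of elliptic cusp forms and the invariants of one finite group. No $L$-value appears in it.
\end{itemize}

\subsection{Overview of the article}
Section~\ref{preli} fixes notation and recalls the results of \cite{BG}. In Section~\ref{endo} we evaluate the endoscopic terms of the three trace formulas. They are compared in Section~\ref{disc}, and the cohomology is computed in Section~\ref{coh}.

\section{Preliminaries}\label{preli}

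\subsection{Structure theory}
Let $G$ be the Chevalley group of type $G_2$ and $\Gamma=G(\Z)$. Let $\alpha_1$ and $\alpha_2$ be the short and the long simple root, so that $\gamma_1=2\alpha_1+\alpha_2$ and $\gamma_2=3\alpha_1+2\alpha_2$. The standard parabolic subgroup $P_i$ has Levi factor $M_i\cong\GL_2$ with root $\alpha_i$. Put
\[
a=m_1+1,\qquad b=m_2+1,\qquad \nu=\lambda+\rho=a\gamma_1+b\gamma_2 .
\]
The positive roots form three orthogonal pairs $(\beta_j,\beta_j')$ with $\beta_j$ short:
\[
\begin{array}{c|cc|cc}
j&\beta_j&\beta'_j&x_j=\langle\nu,\beta_j^\vee\rangle&y_j=\langle\nu,\beta_j'^{\vee}\rangle\\ \hline
1&\alpha_1&3\alpha_1+2\alpha_2&a&a+2b\\
2&\alpha_1+\alpha_2&3\alpha_1+\alpha_2&a+3b&a+b\\
3&2\alpha_1+\alpha_2&\alpha_2&2a+3b&b
\end{array}
\]
We write $s_k$ for the dimension of the space of cusp forms of weight $k$ for $\SL_2(\Z)$. Thus $s_k=0$ if $k$ is odd or $k<12$. The $\Q$-vector space $S_k=H^1_!(\GL_2(\Z),\Sym^{k-2})$ has dimension $s_k$.

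\subsection{Cohomological representations}\label{reps}
For odd $x>0$, let $\delta_x$ be the discrete series of $\PGL_2(\R)$ of weight $x+1$. By \cite{SR,VZ} (see also \cite{LS}), the irreducible unitary representations of $G(\R)$ with infinitesimal character $\nu$ are the following. We list the degrees in which their $(\mathfrak g,K_\infty)$-cohomology with coefficients in $\m_\lambda$ is nonzero. In each of these degrees it has dimension one.
\begin{itemize}
\item Three discrete series $D_0,D_1,D_2$, in degree $4$. In the chamber of the Harish-Chandra parameter, no simple root is compact for the generic member $D_0$, and only $\alpha_i$ is compact for $D_i$, $i=1,2$.
\item If $b=1$, the Langlands quotient $J_1$ of $I_1=\Ind_{P_1}^G(\delta_{2a+3}\otimes|\gamma_2|^{1/2})$, in degrees $3,5$.
\item If $a=1$, the Langlands quotient $J_2$ of $I_2=\Ind_{P_2}^G(\delta_{2b+1}\otimes|\gamma_1|^{1/2})$, in degrees $3,5$.
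\item If $\lambda=0$, the trivial representation $\one$, in degrees $0,4,8$.
\end{itemize}
Induction is normalized. We identify representations with their characters, and omit terms involving $I_i$ or $J_i$ when these are not defined. By \cite[Theorem 8.2]{AJ},
\begin{equation}\label{char}
J_i=I_i-D_0-D_i\qquad(i=1,2).
\end{equation}

An \emph{eigensystem} is a character of the Hecke algebra of $G(\widehat\Z)$, that is, a family $c=(c_p)_p$ of semisimple classes in $\widehat G=G_2(\C)$. Let $m_c(\pi)$ be the multiplicity of $\pi$ in the $c$-eigenspace of $L^2_{disc}(\Gamma\backslash G(\R))$, and put $m(\pi)=\sum_cm_c(\pi)$. Let $c_0$ be the eigensystem of the constant functions. By strong approximation, the $c_0$-eigenspace and the $\one$-isotypic subspace both consist of the constants.

\subsection{The compact form}
Let $G^c$ be the form of $G$ that is compact over $\R$ and split at every prime. It has a reductive model over $\Z$ of class number one, and $G^c(\Z)\cong G_2(\mathbb F_2)$ \cite{Gross}. The level one automorphic forms of weight $\lambda$ on $G^c$ therefore form a space of dimension
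\[
d(\lambda)=\frac1{12096}\sum_{g\in G^c(\Z)}\mathrm{tr}(g\mid\m_\lambda\otimes\C).
\]
Let $d(c)$ be the dimension of its $c$-eigenspace. A semisimple class of $G_2(\C)$ is determined by its characteristic polynomial in the $7$-dimensional representation. So $d(\lambda)$ is given by Weyl's character formula and the following count of elements \cite[\S8]{CR}, in which $\Phi_n$ is the $n$-th cyclotomic polynomial.
\[
\begin{array}{lr|lr|lr}
\Phi_1^7&1&\Phi_1^3\Phi_4^2&378&\Phi_1\Phi_7&1728\\
\Phi_1^3\Phi_2^4&315&\Phi_1\Phi_2^2\Phi_4^2&378&\Phi_1\Phi_2^2\Phi_8&1512\\
\Phi_1\Phi_3^3&56&\Phi_1\Phi_3\Phi_6^2&504&\Phi_1\Phi_4\Phi_8&1512\\
\Phi_1^3\Phi_3^2&672&\Phi_1\Phi_2^2\Phi_3\Phi_6&2016&\Phi_1\Phi_3\Phi_{12}&3024
\end{array}
\]

\subsection{Boundary and Eisenstein cohomology}
The space $\rS_\Gamma$ has dimension $8$, and $\Gamma$ has virtual cohomological dimension $6$. We restate \cite[Theorems 8 and 9]{BG} without division into cases. Put $\eta=1$ if $m_1,m_2$ are both even and nonzero, and $\eta'=1$ if one of them is zero and the other odd. Otherwise these numbers are $0$.

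\begin{thm}[Bajpai--Guan]\label{BGthm}
The boundary cohomology is
\[
H^q(\partial\rS_\Gamma,\tm_\lambda)\cong
\begin{cases}
\Q\text{ if }\lambda=0,\text{ and }0\text{ otherwise},&q=0,7,\\
S_{m_1+2}\oplus S_{m_2+2}\oplus\Q^{\eta},&q=1,6,\\
S_{m_1+3m_2+5}\oplus S_{m_1+m_2+3}\oplus\Q^{\eta'},&q=2,5,\\
S_{2m_1+3m_2+6}\oplus S_{m_1+2m_2+4},&q=3,4.
\end{cases}
\]
The map $r^q$ is zero for $q=1,2,7$ and surjective for $q=0,5,6$. Over $\C$, each eigenform $f$ in the last line contributes one dimension to exactly one of $H^3_{Eis}$ and $H^4_{Eis}$. It contributes to $H^3_{Eis}$ if and only if either $m_2=0$, $f$ belongs to the first summand and $L(\frac12,f)\ne0$, or $m_1=0$, $f$ belongs to the second summand and $L(\frac12,\Sym^3f)\neq0$.
\end{thm}

\subsection{Central values}
For $w>0$ let $R_w$ be the representation of the Weil group of $\R$ induced from $z\mapsto(z/|z|)^w$. Its root number is $i^{w+1}$. In level one, a global root number equals its archimedean factor.

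\begin{lema}\label{central}
Let $f$ be a cuspidal eigenform of level one and weight $k$. Then $L(\frac12,\Sym^3f)=0$. Moreover $L(\frac12,f)\neq0$ if and only if $4\mid k$.
\end{lema}

\begin{proof}
The vanishing statements are well known. We have $\Sym^3R_{k-1}=R_{3k-3}\oplus R_{k-1}$, so the entire function $L(s,\Sym^3f)$ \cite{KS} has root number $i^{4k-2}=-1$. The root number of $f$ is $i^k$, which is $-1$ if $4\nmid k$. The nonvanishing for $4\mid k$ is the main theorem of \cite{Jin}.
\end{proof}

\section{Contribution of the endoscopic groups}\label{endo}

\subsection{Triality}
Let $Y=\PGSO_8$ be the split adjoint group of type $D_4$, $\theta$ a pinned automorphism of order $3$, and $\tY=Y\rtimes\theta$. Then $\widehat G=\mathrm{Spin}_8(\C)^\theta$. This identifies the weights of $G$ with the $\theta$-invariant characters of the maximal torus $T_Y$. The root $\alpha_1$ becomes the central simple root, and $\alpha_2$ the sum of the three outer ones. In the usual coordinates,
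\begin{equation}\label{coord}
\gamma_1=(1,1,0,0),\qquad\gamma_2=(2,1,1,0),\qquad\nu=(a+2b,a+b,b,0).
\end{equation}
Note that $\nu$ is regular for $Y$. The standard representation of $\mathrm{Spin}_8(\C)$ restricts to $\widehat G$ as the sum of the $7$-dimensional and the trivial representation. Hence distinct eigensystems of $G$ give distinct eigensystems of $Y$.

\subsection{Three trace formulas}
Let $E$ be the split group $\SO_4$. Its dual group is the centralizer of an involution $t\in\widehat G$, and also the centralizer of $t\theta$ in $\mathrm{Spin}_8(\C)$. We write $\cI^X$ and $\cS^X$ for the discrete parts of the invariant and the stable trace formula of $X$. We keep only the terms whose infinitesimal character maps to $\nu$. By \cite{Ar03} and \cite[X.8]{MW}, for matching test functions,
\begin{align}
\cI^{G}&=\cS^G+\tfrac12\cS^E+\tfrac13\cS^{\PGL_3},\label{TF1}\\
\cI^{G^c}&=\cS^G+\tfrac12\cS^E+\tfrac13\cS^{\PGL_3},\label{TF2}\\
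\cI^{\tY}&=\cS^G+\tfrac12\cS^E+\cS^{\SL_3}.\label{TF3}
\end{align}
The groups and coefficients in \eqref{TF3} are computed in \cite[\S7.2]{Gan}. We take the test function to be zero on the non-split form of $\tY$ that appears there. The dual group $\PGL_3(\C)$ of $\SL_3$ maps to $\SO_8(\C)$ by the adjoint representation.

Transfer factors have the Whittaker normalization, extended to the pure inner form $G^c$ as in \cite{Kal}. We use the following local results.
\begin{enumerate}
\item[(T1)] At every prime, the transfer of spherical functions is dual to the map on Satake parameters \cite{Hales,LMW,LW}. In ordinary endoscopy, their transfer to a ramified endoscopic group is zero \cite[Proposition 7.5]{Kott}.
\item[(T2)] At the real place, the dual map $\Tr$ sends stable tempered virtual characters to tempered (twisted) virtual characters, and it commutes with parabolic induction \cite{Sh}, \cite[IV.3]{MW}, \cite[Lemma 1.8]{GST}.
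\end{enumerate}
From now on all test functions are spherical at every prime.

\subsection{Vanishing of the remaining terms}

\begin{lema}\label{vanish}
For each of the groups above, and for $\tY$, the distribution $\cI^X$ is the (twisted) trace on the corresponding part of the discrete spectrum. Moreover $\cS^E=\cI^E$ and $\cS^{\PGL_3}=\cS^{\SL_3}=0$.
\end{lema}

\begin{proof}
A unitary representation is its own Hermitian dual. Hence:
\begin{itemize}
\item[$(*)$] if a unitary representation of $\SL_3(\R)$ has a real infinitesimal character, its dominant representative takes the same value on the two simple coroots.
\end{itemize}

Any further term of $\cI^X$ comes from a proper Levi subgroup $M$, a unitary discrete automorphic representation $\sigma$ of $M$, and a (twisted) Weyl element $w$ that normalizes $M$, fixes $\sigma$ and fixes no nonzero vector of $\mathfrak a_M$. After multiplying $w$ by an element of the Weyl group of $M$, we may assume that it fixes a representative of the infinitesimal character of $\sigma$. This representative is regular for $X$. In the untwisted cases we get $w=1$, which is impossible.

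For $\tY$ we conjugate so that the representative is $\nu$, and then $w=\theta$. On the plane orthogonal to its fixed space, $\theta$ is a rotation of order $3$. So $\mathfrak a_M$ is this plane, and the roots of $M$ are the $\theta$-fixed roots $\pm\beta_1,\pm\beta_2,\pm\beta_3$. They form a system of type $A_2$, and $\nu$ has the values $x_1\ne x_2$ on its simple coroots. This contradicts $(*)$.

The groups $E$, $\PGL_3$ and $\SL_3$ have only factors of type $A$. Their proper elliptic endoscopic groups are therefore non-split, hence ramified at some prime. By (T1), $\cS^X=\cI^X$ for these three groups. The values on the simple coroots are $\{x_1,x_2\}$ for $\PGL_3$ and $\{y_2,y_3\}$ for $\SL_3$. They are distinct in both cases, so $\cI^X=0$ by $(*)$.
\end{proof}

By (T1) and the linear independence of eigensystems, each of \eqref{TF1}--\eqref{TF3} splits into identities indexed by $c$. We write $\cI^X_c$ and $\cS^X_c$ for the terms belonging to $c$. They are finite linear combinations of (twisted) characters of real groups, and $\cS^X_c$ is stable.

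\subsection{The group $\SO_4$}
The isogeny $E\to\PGL_2\times\PGL_2$ induces a bijection
\[
E(\Z)\backslash E(\R)\longrightarrow(\PGL_2(\Z)\backslash\PGL_2(\R))^2 .
\]
It is surjective because $\PGL_2(\Z)$ meets both components of $\PGL_2(\R)$. It is injective because a $\mu_2$-torsor over $\Z$ with a real point is trivial. Split groups over $\Z$ have class number one, and Satake parameters are compatible with isogenies. So the level one discrete spectrum of $E$ is the sum of the restrictions of the products $f\boxtimes g$, where $f$ and $g$ run over the level one discrete representations of $\PGL_2$. We attach $f$ to the short root, and write $c(f,g)$ for the resulting eigensystem of $G$.

The infinitesimal characters of $E$ above $\nu$ are the three pairs $(x_j,y_j)$. For a positive integer $x$, the level one discrete representations of $\PGL_2$ with infinitesimal character $x$ are the cuspidal eigenforms of weight $x+1$, together with $\one$ if $x=1$. Define:
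\begin{itemize}
\item $n_j(c)$, the number of pairs of cuspidal eigenforms of weights $(x_j+1,y_j+1)$ with $c(f,g)=c$;
\item $v_1(c)$, the number of cuspidal eigenforms $f$ of weight $2a+4$ with $c(f,\one)=c$ if $b=1$, and $0$ if $b>1$;
\item $v_2(c)$, the number of cuspidal eigenforms $g$ of weight $2b+2$ with $c(\one,g)=c$ if $a=1$, and $0$ if $a>1$.
\end{itemize}
These numbers vanish at $c_0$. Indeed $c_0$ has the eigenvalue $p^3$ in the $7$-dimensional representation, whereas the eigenvalues of these eigensystems have absolute value at most $p$.

For odd $x_j,y_j$, the restriction $\Theta_j$ of $\delta_{x_j}\boxtimes\delta_{y_j}$ to $E(\R)$ is the sum of the two members of a discrete $L$-packet. The maximal Levi subgroups of $E$ are identified with $M_1$ and $M_2$. Let $I_i^E$ be induced from the same representation of $M_i(\R)$ as $I_i$. On $\PGL_2(\R)$, the character $\one+\delta_1$ is that of a principal series. Therefore
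\begin{equation}\label{SE}
\cS^E_c=\sum_{j=1}^3N_j\Theta_j+\sum_{i=1}^2v_i(c)I_i^E,
\end{equation}
where
\[
N_1=n_1(c)-v_2(c),\qquad N_2=n_2(c),\qquad N_3=n_3(c)-v_1(c).
\]
If $x_j,y_j$ are even, then $N_j=0$ and the term is omitted.

\subsection{Transfer at the real place}

\begin{lema}\label{signs}
We have the following transfers.
\[
\begin{array}{c|c|c}
&\text{to }G(\R)&\text{to }G^c(\R)\\ \hline
D_0+D_1+D_2&D_0+D_1+D_2&\m_\lambda\\
\Theta_1&D_0-D_1+D_2&-\m_\lambda\\
\Theta_2&D_0-D_1-D_2&\m_\lambda\\
\Theta_3&D_0+D_1-D_2&-\m_\lambda\\
I_i\text{ or }I_i^E&I_i&0
\end{array}
\]
\end{lema}

\begin{proof}
The last row follows from (T2), since $G^c(\R)$ has no proper parabolic subgroup. For the other rows we apply Shelstad's identities \cite{Sh}, in the form of \cite[\S5.6]{Kal}. The Kottwitz sign of $G^c_\R$ is $(-1)^4=1$.

Let $A$ be a compact maximal torus. The component group of the discrete parameter is $X^*(A)/2X^*(A)$. The endoscopic element belonging to $\Theta_j$ is the class of $\beta_j$, because $\pm\beta_j^\vee,\pm\beta_j'^\vee$ are exactly the coroots that pair evenly with $\beta_j$. A member $\pi\in\{D_0,D_1,D_2,\m_\lambda\}$ differs from $D_0$ by a class $\mu\in H^1(\R,A)=X_*(A)/2X_*(A)$, and its coefficient is $(-1)^{\langle\beta_j,\mu\rangle}$. Twisting by $\mu$ changes the type, compact or noncompact, of exactly those roots that pair oddly with $\mu$. So the coefficient is $1$ if and only if $\beta_j$ has the same type for $\pi$ as for $D_0$. Among $\beta_1,\beta_2,\beta_3$, the compact root is $\beta_2$ for $D_0$, $\beta_1$ for $D_1$ and $\beta_3$ for $D_2$. All three are compact for $G^c$. This gives the table.
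\end{proof}

Put $\mu_1=\gamma_2/2$ and $\mu_2=\gamma_1/2$. By \eqref{coord}, $\|\mu_1\|^2=\frac32$ and $\|\mu_2\|^2=\frac12$.

\begin{lema}\label{twisted}
The characters $I_i$ and $I_i^E$ have the same transfer $\widetilde I_i$ to $\tY(\R)$. It is the twisted character of a standard module of $Y(\R)$ with Langlands exponent $\mu_i$, on which $\theta$ acts with order dividing $3$.
\end{lema}

\begin{proof}
The $\theta$-stable Levi subgroup $L_i\subset Y$ that corresponds to $M_i$ has as simple roots the central root if $i=1$, and the three outer roots if $i=2$. As a Levi subgroup of $G$, the group $M_i$ is endoscopic for $L_i\rtimes\theta$ with element $\theta$. As a Levi subgroup of $E$ it is endoscopic with element $t\theta$, where $t$ lies in the torus $Z(\widehat M_i)=Z(\widehat L_i)^{\theta,0}$. These two data are equivalent. By (T2), both transfers are induced from the transfer to $L_i\rtimes\theta$ of the inducing representation $\delta\otimes e^{\mu_i}$ of $M_i(\R)$.

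For $i=1$, the split torus $(1-\theta)T_Y$ is central in $L_1$. The quotient is $M_1$, and $\theta$ acts trivially on it. The transfer is the pull-back along the surjection $L_1(\R)\to M_1(\R)$, with $\theta$ acting as the identity.

For $i=2$, we have $L_2=\GL_2^3/\{(z_1,z_2,z_3)\in\mathbb G_m^3:z_1z_2z_3=1\}$, and $\theta$ permutes the factors. This is base change for the split cubic algebra. The transfer of $\delta$ is $\delta\boxtimes\delta\boxtimes\delta$, with $\theta$ permuting the factors.

In both cases we obtain an irreducible tempered representation twisted by $\mu_i$. By \eqref{coord}, $\mu_i$ is positive on the simple coroots outside $L_i$. The induced representation is therefore a standard module.
\end{proof}

We denote the Langlands quotient of this standard module by $\Pi_i$, and its multiplicity in $L^2_{disc}(Y(\Z)\backslash Y(\R))$ by $m_Y(\Pi_i)$.

\section{The discrete spectrum}\label{disc}

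\subsection{Comparison with the compact form}

\begin{prop}\label{compact}
Let $c\neq c_0$. There is a number $\kappa$ such that
\begin{equation}\label{SG}
\cS^G_c=\kappa(D_0+D_1+D_2)+\sum_{i=1}^2\bigl(m_c(J_i)-\tfrac12v_i(c)\bigr)I_i .
\end{equation}
Moreover,
\begin{align*}
m_c(D_0)&=d(c)+N_1+N_3+m_c(J_1)+m_c(J_2),\\
m_c(D_1)&=d(c)-N_2+N_3+m_c(J_1),\\
m_c(D_2)&=d(c)+N_1-N_2+m_c(J_2).
\end{align*}
\end{prop}

\begin{proof}
By Lemma~\ref{vanish} and \S\ref{reps}, $\cI^G_c=\sum m_c(D_i)D_i+\sum m_c(J_i)J_i$. By \eqref{TF1}, $\cS^G_c=\cI^G_c-\frac12\Tr(\cS^E_c)$. Expand this in the $D_i$ and $I_i$, using \eqref{char}, \eqref{SE} and Lemma~\ref{signs}. The coefficient of $I_i$ is the one in \eqref{SG}. The character $I_i$ is stable, being induced from $\GL_2$. So the remaining combination of discrete series is stable, and its three coefficients have a common value $\kappa$. Explicitly,
\begin{align*}
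m_c(D_0)-m_c(J_1)-m_c(J_2)&=\kappa+\tfrac12(N_1+N_2+N_3),\\
m_c(D_1)-m_c(J_1)&=\kappa+\tfrac12(-N_1-N_2+N_3),\\
m_c(D_2)-m_c(J_2)&=\kappa+\tfrac12(N_1-N_2-N_3).
\end{align*}
Formula \eqref{TF2} and Lemma~\ref{signs} give $d(c)=\kappa+\frac12(-N_1+N_2-N_3)$. Now eliminate $\kappa$.
\end{proof}

\subsection{Comparison with $\PGSO_8$}

\begin{prop}\label{bound}
If $b=1$, then $m(J_1)\le m_Y(\Pi_1)$. If $a=1$, and either $b>1$ or $m(J_1)=0$, then $m(J_2)\le m_Y(\Pi_2)$.
\end{prop}

\begin{proof}
Let $c\neq c_0$. Insert \eqref{SE} and \eqref{SG} in \eqref{TF3}. By Lemma~\ref{twisted} the terms in $v_i(c)$ cancel, and by (T2) we get
\begin{equation}\label{key}
\cI^{\tY}_c=m_c(J_1)\widetilde I_1+m_c(J_2)\widetilde I_2+(\text{tempered twisted characters}).
\end{equation}
The twisted characters of distinct $\theta$-stable irreducible representations are linearly independent. A standard module contains its Langlands quotient once, and its other constituents have strictly shorter Langlands exponents. Since $\|\mu_1\|>\|\mu_2\|>0$, the coefficient of $\Pi_1$ on the right of \eqref{key} is $m_c(J_1)$. Under the second hypothesis, the coefficient of $\Pi_2$ is $m_c(J_2)$.

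By Lemma~\ref{vanish}, the coefficient of $\Pi_i$ on the left is the trace of an operator of order dividing $3$ on the multiplicity space of $\Pi_i$ in the $c$-eigenspace. Its absolute value is at most the dimension of that space. Summing over $c$ gives the result.
\end{proof}

\subsection{Multiplicities for $\SO_8$}
We recall Arthur's theorem \cite[Theorem 1.5.2]{Ar13} for the split group $\SO_8$, in level one and with infinitesimal character $\nu$. This setting is treated in \cite[\S3]{CR} and \cite[\S4]{Taibi}. A parameter is a formal sum $\psi=\bigoplus_r\pi_r[d_r]$, where $\pi_r$ is a self-dual cuspidal representation of $\PGL_{k_r}$ of level one and $\sum k_rd_r=8$. We write $[d]$ for $\one[d]$. The multiplicity of $\Pi$ in $L^2_{disc}(\SO_8(\Z)\backslash\SO_8(\R))$ is at most $\sum m_\psi$. Here $\psi$ runs over the parameters whose real packet contains $\Pi$, with a character $\langle\cdot,\Pi\rangle$ that restricts to Arthur's character $\varepsilon_\psi$. One has $m_\psi=1$ if some $k_rd_r$ is odd. We need three further facts.

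\begin{enumerate}
\item[(A1)] Each $\pi_{r,\infty}$ is tempered, by Clozel's purity lemma. The coordinates of $\nu$ and their negatives are partitioned into segments of consecutive integers. The summand $\pi_r[d_r]$ gives $k_r$ segments of length $d_r$, centred at the entries of the infinitesimal character of $\pi_r$.

\item[(A2)] The real packet is an Adams--Johnson packet and has no multiplicities \cite{AMR}. Its members are cohomologically induced from characters of inner forms of one group $L$. The Langlands exponent of a member is the restriction of $\rho_L$ to a maximal split torus of the inner form \cite[\S6]{VZ}. Its squared length is thus at most
\[
\|\rho_L\|^2=\sum_r k_rd_r(d_r^2-1)/24 .
\]
If equality holds, the inner form is quasi-split, and the member lies in the $L$-packet of the Langlands parameter $\phi_\psi$ attached to $\psi_\infty$. Segments of length $1,2,3$ contribute $0,\frac14,1$ to this sum.

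\item[(A3)] Let $\pi[2]$ be a summand of dimension $4$. Let $z$ act by $-1$ on it and by $1$ on the other summands. Then $\varepsilon_\psi(z)=\prod\varepsilon(\pi\times\pi_r)^{\min(2,d_r)}$, the product being over the other summands. If $\Pi$ lies in the $L$-packet of $\phi_\psi$, then $\langle z,\Pi\rangle=1$. Indeed $\langle\cdot,\Pi\rangle$ factors through the component group of $\phi_\psi$ \cite[Proposition 7.4.1]{Ar13}. The element $z$ is trivial there, because it lies in the torus acting by inverse scalars on the parameters of $\pi_\infty|\cdot|^{1/2}$ and $\pi_\infty|\cdot|^{-1/2}$.
\end{enumerate}

\begin{prop}\label{so8}
If $\lambda$ is exceptional, then $m_Y(\Pi_1)\le s_{2m_1+6}$. In all other cases in which $\Pi_i$ is defined, $m_Y(\Pi_i)=0$.
\end{prop}

\begin{proof}
The group $T_Y(\Z)$ meets every component of $Y(\R)$. So $\SO_8(\Z)\backslash\SO_8(\R)\to Y(\Z)\backslash Y(\R)$ is surjective, and pull-back of $L^2$-functions is injective. It suffices to bound the multiplicity of one irreducible constituent $\Pi$ of $\Pi_i|_{\SO_8(\R)}$. Its Langlands exponent has length $\|\mu_i\|$. Let $\psi$ be a parameter that contributes to this multiplicity.

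\emph{Case 1: $b=1$, $a>1$.} Each segment lies in $\pm\{a+1,a+2\}$ or in $\{-1,0,0,1\}$. Segments of the first kind contribute at most $\frac12$ in total to the sum in (A2), and those of the second kind at most $1$. Since $\|\mu_1\|^2=\frac32$, both bounds are attained. Hence the lengths are $2,2,3,1$, and $\Pi$ lies in the $L$-packet of $\phi_\psi$. By (A1),
\[
\psi=\pi[2]\oplus[3]\oplus[1],
\]
where $\pi$ is generated by an eigenform of weight $2a+4$. There are $s_{2a+4}$ such parameters, each with $m_\psi=1$. By (A3) we need $1=\varepsilon_\psi(z)=\varepsilon(\pi)^3=(-1)^a$, which says that $m_1$ is odd.

\emph{Case 2: $a=1$, $b>1$.} The numbers to be partitioned are $\pm(2b+1),\pm(b+1),\pm b,0,0$. The only possible segments of length greater than $1$ are $\pm\{b,b+1\}$. Since $\|\mu_2\|^2=\frac12$, both occur, and $\Pi$ lies in the $L$-packet of $\phi_\psi$. Thus $\psi=\pi[2]\oplus\psi'$, where $\pi_\infty$ has parameter $R_{2b+1}$ and all summands of $\psi'$ have $d_r=1$. By (A1), $\psi'_\infty$ is the sum of $R_{4b+2}$ and two characters of order at most $2$. Hence
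\[
R_{2b+1}\otimes\psi'_\infty=R_{6b+3}\oplus R_{2b+1}^{\oplus3},\qquad
\varepsilon_\psi(z)=i^{(6b+4)+3(2b+2)}=-1 .
\]
By (A3), $\psi$ does not contribute.

\emph{Case 3: $a=b=1$.} Each $\pi_r$ is algebraic of motivic weight at most $6$. The only algebraic cuspidal representation of level one and motivic weight less than $11$ is $\one$ \cite[Theorem F]{CL}. So $\psi=[7]\oplus[1]$. An automorphic representation of level one with this parameter is trivial at every prime. By strong approximation it is one-dimensional, so its real component is not $\Pi$.
\end{proof}

\subsection{A summary of the discrete spectrum}
Put $u_2(c)=v_2(c)$. Put $u_1(c)=v_1(c)$ if $m_1$ is even, and $u_1(c)=0$ if $m_1$ is odd.

\begin{thm}\label{spectrum}
Let $\lambda$ be any dominant weight and $c\ne c_0$ an eigensystem.
\begin{enumerate}
\item The representation $J_2$ does not occur in $L^2_{disc}(\Gamma\backslash G(\R))$, and $J_1$ does not occur unless $\lambda$ is exceptional.
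\item If $\lambda$ is exceptional, then $m_c(J_1)=v_1(c)$ and $m(J_1)=s_{2m_1+6}$. The $J_1$-isotypic subspace is spanned by residues of Eisenstein series.
\item The discrete series occur only in the cuspidal spectrum, with multiplicities
\begin{align*}
m_c(D_0)&=d(c)+n_1(c)+n_3(c)-u_1(c)-u_2(c),\\
m_c(D_1)&=d(c)-n_2(c)+n_3(c)-u_1(c),\\
m_c(D_2)&=d(c)+n_1(c)-n_2(c)-u_2(c).
\end{align*}
\end{enumerate}
\end{thm}

For $m_1=0$ and $m_2>0$, the formula for the quaternionic discrete series $D_1$ is due to Dalal \cite{Dalal}.

\begin{proof}
Part (1), and the inequality $m(J_1)\le s_{2m_1+6}$ in (2), follow from Propositions~\ref{bound} and~\ref{so8}.

Let $\lambda$ be exceptional and $f$ a cuspidal eigenform of weight $2m_1+6$. This weight is divisible by $4$, so $L(\frac12,f)\ne0$ by Lemma~\ref{central}. The Eisenstein series attached to $P_1$ and $f$ therefore has a pole at $\gamma_2/2$. Its residues generate a square integrable representation, the tensor product of the local Langlands quotients \cite{LS,Kim}. This representation has level one, real component $J_1$ and eigensystem $c(f,\one)$. Distinct $f$ give distinct cuspidal supports. These $s_{2m_1+6}$ representations attain the upper bound, which proves (2).

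A discrete automorphic representation that is tempered at infinity is cuspidal \cite{Wallach}. The formulas in (3) follow by inserting (1) and (2) in Proposition~\ref{compact}.
\end{proof}

\section{The full cohomology}\label{coh}

\subsection{Main result on the cohomology of $G_2(\Z)$}
We number the cases as in \cite{BG}. Case 7 is that of the exceptional weights.

\begin{thm}\label{main}
Let $\lambda=m_1\gamma_1+m_2\gamma_2$ be any dominant weight and put $d=d(\lambda)$.

\smallskip\noindent
{\rm(a)} The inner cohomology $H^q_!(\rS_\Gamma,\tm_\lambda)$ vanishes for $q\ne4$. For $\lambda\neq0$, its complexification is the cuspidal cohomology. The dimension $h$ of $H^4_!$ is as follows.
\begin{enumerate}
\item Case 1: $m_1=m_2=0$. Then $h=1$.
\item Case 2: $m_1=0$, $m_2>0$ even. Then $h=3d+2s_{3m_2+6}\,s_{m_2+2}-2s_{2m_2+4}$.
\item Case 3: $m_1=0$, $m_2$ odd. Then $h=3d-2s_{3m_2+5}\,s_{m_2+3}-2s_{2m_2+4}$.
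\item Case 4: $m_1>0$ even, $m_2=0$. Then $h=3d+2s_{m_1+2}\,s_{m_1+4}-2s_{2m_1+6}$.
\item Case 5: $m_1>0$ even, $m_2>0$ even. Then
\[h=3d+2s_{m_1+2}\,s_{m_1+2m_2+4}+2s_{2m_1+3m_2+6}\,s_{m_2+2}.\]
\item Case 6: $m_1>0$ even, $m_2$ odd. Then
\[h=3d+2s_{m_1+2}\,s_{m_1+2m_2+4}-2s_{m_1+3m_2+5}\,s_{m_1+m_2+3}.\]
\item Case 7: $m_1$ odd, $m_2=0$. Then $h=3d-2s_{m_1+5}\,s_{m_1+3}$.
\item Case 8: $m_1$ odd, $m_2>0$ even. Then
\[h=3d+2s_{2m_1+3m_2+6}\,s_{m_2+2}-2s_{m_1+3m_2+5}\,s_{m_1+m_2+3}.\]
\item Case 9: $m_1$ odd, $m_2$ odd. Then $h=3d$.
\end{enumerate}

\smallskip\noindent
{\rm(b)} In Case 7, the map $r^q$ is surjective for $q=0,3,5,6$. In all other cases it is surjective for $q=0,4,5,6$. It is zero in the remaining degrees.

\smallskip\noindent
{\rm(c)} In Case 1, $H^q(G_2(\Z),\Q)$ is $\Q$ for $q=0,4$ and zero otherwise. In Case 7,
\[
H^q(G_2(\Z),\m_\lambda)\cong
\begin{cases}
S_{2m_1+6},&q=3,\\
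\Q^h,&q=4,\\
S_{m_1+5}\oplus S_{m_1+3}\oplus\Q,&q=5,\\
0,&\text{otherwise}.
\end{cases}
\]
In all other cases,
\[
H^q(G_2(\Z),\m_\lambda)\cong
\begin{cases}
\Q^h\oplus S_{2m_1+3m_2+6}\oplus S_{m_1+2m_2+4},&q=4,\\
S_{m_1+3m_2+5}\oplus S_{m_1+m_2+3}\oplus\Q^{\eta'},&q=5,\\
S_{m_1+2}\oplus S_{m_2+2}\oplus\Q^{\eta},&q=6,\\
0,&\text{otherwise},
\end{cases}
\]
where $\eta'=1$ in Case 3, $\eta=1$ in Case 5, and they are $0$ otherwise.
\end{thm}

For example, for $(m_1,m_2)=(3,0)$ we have $d=0$, and the cohomology is $\Q$ in degrees $3$ and $5$. For $(6,0)$ we have $d=h=1$, and the cohomology is $\Q^2$ in degree $4$. For $(3,3)$ the boundary has no cohomology, but $d=1$ and $H^4\cong\Q^3$.

Let $e(x)$ be the Euler characteristic of $H^\bullet(\SL_2(\Z),\Sym^{x-1})$. Thus $e(1)=1$, $e(x)=0$ for even $x$, and $e(x)=-1-2s_{x+1}$ for odd $x>1$. Taking the alternating sum in each case of the theorem gives a single formula.

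\begin{cor}
For every $\lambda$, the Euler characteristic of $H^\bullet(G_2(\Z),\m_\lambda)$ is
\[
3d(\lambda)+\tfrac12\bigl(e(x_1)e(y_1)-e(x_2)e(y_2)+e(x_3)e(y_3)\bigr).
\]
\end{cor}

\subsection{General strategy}
Let $H^q_{(2)}$ be the image in $H^q(\rS_\Gamma,\tm_\lambda\otimes\C)$ of the $(\mathfrak g,K_\infty)$-cohomology of the discrete spectrum. The cohomology of the cuspidal spectrum injects, and by \cite{Borel,BoGa}
\begin{equation}\label{chain}
H^q_{cusp}\subset H^q_!\otimes\C\subset H^q_{(2)} .
\end{equation}
By Theorem~\ref{spectrum}, the outer terms can differ only through the residual copies of $J_1$ and, for $\lambda=0$, the constants. We treat these in turn.

\subsection{The residual classes}

\begin{lema}\label{residual}
If $\lambda$ is exceptional, then $H^3_!=H^5_!=0$.
\end{lema}

\begin{proof}
By Theorem~\ref{spectrum}, $H^3_{(2)}$ is spanned by classes $\omega_f$, one for each cuspidal eigenform $f$ of weight $2m_1+6$. The restriction of $\omega_f$ to the face of $P_1$ is a nonzero class of type $f$ \cite[Theorem 16]{BG}.

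We recall the reason. The constant term embeds $J_1$ in $I'=\Ind_{P_1}^G(\delta_{2a+3}\otimes|\gamma_2|^{-1/2})$. By \eqref{char} the quotient has constituents $D_0$ and $D_1$, so it has no cohomology in degree $2$. Hence the cohomology of $J_1$ in degree $3$ injects into that of $I'$. This is the lowest degree for $I'$, and by \cite[III.3.3]{BW} it is the part of type $f$ in the cohomology of the face.

The classes $r^3(\omega_f)$ are therefore linearly independent, and $H^3_!=0$ by \eqref{chain}. Since $\m_\lambda$ is self-dual and $G(\R)$ is connected, $H^5_!$ is Poincar\'e dual to $H^3_!$.
\end{proof}

\subsection{The invariant class}

\begin{lema}\label{pont}
We have $H^4(\Gamma,\Q)\neq0$.
\end{lema}

\begin{proof}
The representation $V=\m_{\gamma_1}$ carries an invariant quadratic form of signature $(3,4)$. The associated flat real bundle on the classifying space of $\Gamma$ has a positive definite subbundle $V^+$ of rank $3$. We show that its Pontryagin class $p_1(V^+)\in H^4(\Gamma,\Q)$ is nonzero.

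Let $B$ be an indefinite quaternion division algebra over $\Q$. Its Cayley--Dickson double $B\oplus B$ has an indefinite norm form, so it is the split octonion algebra. This gives a homomorphism $\SL_1(B)\times\SL_1(B)\to G$. It acts on $V=B^0\oplus B$, where $B^0$ is the trace zero part, by
\[
(g,g')\cdot(x,y)=(gxg^{-1},\,g'yg^{-1}).
\]
Choose a torsion-free arithmetic subgroup $\Lambda\subset\SL_1(B)$ such that $\Lambda\times\Lambda$ maps into $\Gamma$. It is the fundamental group of a closed hyperbolic surface $C$.

Let $\xi,\xi'\in H^2(C\times C,\Q)$ be the Euler classes of the two flat $\R^2$-bundles. Up to sign, each is half the Euler class of the tangent bundle of the corresponding factor. So $\xi^2=\xi'^2=0$ and $\xi\xi'\ne0$. The group $\SO(2)\times\SO(2)$ preserves a positive $3$-space of $V_\R$, namely the sum of a fixed line in $B^0_\R$ and the plane $\C\subset M_2(\R)=B_\R$. It acts on this plane with weight $(-1,1)$. Hence $p_1(V^+)$ pulls back to $(\xi'-\xi)^2=-2\xi\xi'\neq0$.
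\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We begin with (b). By Theorem~\ref{BGthm}, only the degrees $3$ and $4$ need attention. By Lemma~\ref{central}, the condition on the symmetric cube is never satisfied. For $m_2=0$, the condition on $L(\frac12,f)$ holds for all $f$ if $m_1$ is odd, and for no $f$ if $m_1$ is even. In Case 7 the second summand $S_{m_1+4}$ is zero, so $r^3$ is surjective and $r^4=0$. In the other cases $r^3=0$ and $r^4$ is surjective.

Next we prove (a) for $\lambda\neq0$. By \S\ref{reps}, $H^q_{(2)}=0$ unless $q\in\{3,4,5\}$. By Theorem~\ref{spectrum}(1) and Lemma~\ref{residual}, $H^3_!=H^5_!=0$. Only the discrete series contribute to $H^4_{(2)}$, and they are cuspidal. So the inclusions \eqref{chain} are equalities in degree $4$, and
\begin{align*}
h&=m(D_0)+m(D_1)+m(D_2)\\
&=3d+2\bigl(s_{x_1+1}s_{y_1+1}-s_{x_2+1}s_{y_2+1}+s_{x_3+1}s_{y_3+1}\bigr)-2\sum_c\bigl(u_1(c)+u_2(c)\bigr).
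\end{align*}
The last sum is $s_{2m_2+4}$ in Cases 2 and 3, $s_{2m_1+6}$ in Case 4, and zero otherwise. Dropping the terms of odd weight and of weight $2$ gives the list in (a).

Now let $\lambda=0$. The only automorphic forms on $G^c$ of this weight are the constants, so $d(c)=0$ for $c\ne c_0$. All $n_j(c)$ and $v_i(c)$ vanish, since the weights involved are at most $6$. By Theorem~\ref{spectrum}, the constants are the only discrete automorphic forms with infinitesimal character $\rho$. Hence $H^q_{(2)}=0$ for $q\ne0,4,8$, and $\dim H^4_{(2)}\le1$. We have $H^0_!=0$, and $H^8=0$ because the virtual cohomological dimension is $6$. The boundary has no cohomology in degree $4$, so $H^4_!=H^4$. By Lemma~\ref{pont}, $h=1$.

Finally, (c) follows from (a), (b) and the boundary cohomology in Theorem~\ref{BGthm}. \qed

\end{document}
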